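\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\LR}{\mathcal{LR}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nR}{\mathbb{R}}
\newcommand{\nC}{\mathbb{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\finl}{~$\scriptstyle\blacksquare$}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
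\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Exa}[Th]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\begin{document}

\title{Generic degrees and the ordering of families from the character table}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W$ be a finite reflection group, real or complex. The Schur elements of its Hecke algebras, and with them the generic degrees and Lusztig's $\ba$-function, have so far been computed one type at a time. We prove a single product formula for all of them. It involves only the character table of $W$ and the Adams operations of the reflection representation. When $W$ is a Coxeter group with any positive weight function, we show that the exponents in this formula also determine the Kazhdan--Lusztig order on families, and that this order is generated by the decomposition numbers of the rational Cherednik algebras of $W$.
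\end{abstract}

\section{Introduction}

Let $W$ be a finite Coxeter group, $L$ a weight function and $\cH$ the corresponding Hecke algebra. Each $E\in\Irr(W)$ has a Schur element $s_E$, a Laurent polynomial in the parameter of $\cH$. The Schur elements give the generic degrees, hence the degrees of many unipotent characters of finite reductive groups. Their valuations define Lusztig's $\ba$-function, from which the families are built. The same objects exist for complex reflection groups. All Schur elements are known, but through separate computations: hook formulas for the infinite series and tables for the exceptional groups (see \cite[Ch.~10, 11]{GP} and \cite{Ch}). We know of no earlier formula that covers all $W$ and all $E$.

Kazhdan--Lusztig theory provides a preorder $\leq_{\LR}$ on $\Irr(W)$, which one would also like to read off from the characters of $W$. With this in mind, Geck \cite{Ge} defined a preorder $\preceq_L$ by recursion over the parabolic subgroups, starting from the values of the $\ba$-function. He proved that it implies $\leq_{\LR}$, and that the two agree for equal parameters. In type $B$, the preorder $\preceq_L$ was identified with the dominance order on symbols by Geck and Iancu \cite{GI} for equal and for asymptotic parameters, and by Guilhot and Jacon \cite{GuJ} whenever the ratio of the parameters is an integer. Closely related orders occur in the category $\cO$ of rational Cherednik algebras \cite{Go,CGG}.

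The purpose of this paper is to show that one set of integers answers both questions, for all types and without recursion. These integers are the multiplicities of $F$ in the product of $E$ with the virtual characters $w\mapsto \tr(w^m)$ of the reflection representation. They are the exponents in a product formula for $s_E$, valid for every complex reflection group (Theorem~\ref{mainA}). This gives a closed expression for the $\ba$-function (Corollary~\ref{afun}). For Coxeter groups, the pairs $(E,F)$ with a non-zero multiplicity generate the Kazhdan--Lusztig order on families, which is thereby identified with the order coming from category $\cO$ (Theorem~\ref{mainB}). We do not assume Lusztig's conjectures P1--P15.

The proofs use the filtration of $\cH$ given by the Knizhnik--Zamolodchikov functor. It is due to Ginzburg, Guay, Opdam and Rouquier \cite{GGOR}, and was compared with the cell filtration in \cite[\S6]{GGOR} and \cite{CGG} in cases where P1--P15 hold. The homotopy in \S\ref{sec-sum} comes from Dunkl, de Jeu and Opdam \cite{DJO,DO}, and the resulting sum formula is an analogue of that of James and Mathas \cite{JM}. Etingof \cite{E1} earlier evaluated the Macdonald--Mehta integral, which corresponds to the trivial representation, by locating its poles through the Cherednik algebra. We add two steps: a duality between the filtrations attached to parameters of opposite sign, and a degree count which detects the ideals compatible with the Kazhdan--Lusztig basis.

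Section~2 fixes the notation and states the two theorems. Section~3 computes the discriminants of the ideals of $\cH$ at each value of the parameter. Section~4 assembles these local results.

\section{Schur elements and the ordering of families}

\subsection{Schur elements}

Let $W\subset GL(V)$ be a finite complex reflection group and $n=\dim V$. Let $e$ be the exponent of $W$ and $\zeta=\exp(2\pi\ii/e)$. We write $\chi_E$ for the character of $E\in\Irr(W)$ and $d_E$ for its dimension. For a reflecting hyperplane $H$, let $W_H$ be its pointwise stabiliser and $s_H$ the generator of $W_H$ with determinant $\exp(2\pi\ii/|W_H|)$.

A \emph{weight function} is a $W$-invariant family $L$ of rational numbers $L_{H,\chi}$, for $\chi\in\Irr(W_H)$, such that $\sum_\chi L_{H,\chi}=0$ for each $H$. The last condition only fixes the scaling of the generators. The Hecke algebra $\cH$ is the quotient of the group algebra of the braid group of $W$ by the relations
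$$\prod_{\chi\in\Irr(W_H)}\bigl(T_H-\chi(s_H)\,v^{L_{H,\chi}}\bigr)=0,$$
where $T_H$ is a braided reflection around $H$ \cite{BMR}. Fractional powers are defined by $v^x=\exp(\pi\ii\theta x)$, with $\theta$ a complex variable. The element
$$z=\frac12\sum_{H,\chi}L_{H,\chi}\sum_{w\in W_H}\chi(w^{-1})\,w=\sum_{s\text{ reflection}}\lambda(s)\,s$$
is central in $\nC W$. It acts on $E$ by a rational number, which we denote by $N_E$.

\begin{Exa}
Let $(W,S)$ be a Coxeter system and let $L(s)$, for $s\in S$, be weights in the sense of \cite{Lu}. Give the weights $L(s)$ and $-L(s)$ to the two characters of $\langle s\rangle$. The relations become $(T_s-v^{L(s)})(T_s+v^{-L(s)})=0$, and $N_E=\sum_s L(s)\chi_E(s)/d_E$, where the sum is over all reflections.\finl
\end{Exa}

Multiplying $L$ by a positive integer $k$ amounts to substituting $v^k$ for $v$. In the proofs we may therefore assume that $L$ is divisible enough for all $N_E$ to lie in $e\nZ$ and for the following known facts to hold.
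\begin{itemize}
\item[(H1)] $\cH$ is free of rank $|W|$ over $\nC[v^{\pm1}]$ \cite{E2}, and split semisimple over $\nC(v)$ \cite{Ma}. The specialisation $v\mapsto1$ labels its irreducible characters by $\Irr(W)$. We still denote them by $\chi_E$.
\item[(H2)] $\cH$ has a canonical symmetrising form $\tau=\sum_E\chi_E/s_E$ \cite{BMM,CCPP}. The \emph{Schur elements} $s_E$ lie in $\nC[v^{\pm1}]$, and $s_E(1)=|W|/d_E$.
\item[(H3)] We have $\val s_E+\deg s_E=2N_E$; see \cite[Prop.~2.8]{BMM} and \cite[\S3.3]{CGG}.
\end{itemize}
For Coxeter groups these facts are classical \cite[Ch.~8, 9]{GP}. In that case $\tau(T_w)=\delta_{w,1}$, the algebra is split over $\nR(v)$, and $T_{w_0}^2$ acts on $E$ by $v^{2N_E}$, where $w_0$ is the longest element. In all cases the $\ba$-function is defined by $\val s_E=-2\ba_E$.

For $\Lambda\subset\Irr(W)$, let $e_\Lambda$ be the sum of the corresponding primitive central idempotents of $\nC(v)\otimes\cH$. We set
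$$\cH_\Lambda=\{h\in\cH\mid e_\Lambda h=h\}.$$

\subsection{The Kazhdan--Lusztig order}\label{sec-KL}

In this subsection $W$ is a Coxeter group and the weights $L(s)$ are positive integers. The bar involution of $\cH$ is given by $\overline v=v^{-1}$ and $\overline{T_w}=T_{w^{-1}}^{-1}$. The Kazhdan--Lusztig element $C_w$ is the unique bar-invariant element of $T_w+\sum_{y<w}v\nZ[v]T_y$ \cite[Ch.~5]{Lu}. The subsets of this basis that span two-sided ideals are the lower sets of a preorder $\leq_{\LR}$ on $W$. Each $E$ occurs in the module of exactly one two-sided cell, so this preorder passes to $\Irr(W)$ \cite{Ge}. The sign representation is minimal. By construction,
\begin{equation}\label{lower}
\Lambda\text{ is a lower set for }\leq_{\LR}\iff\cH_\Lambda\text{ is spanned by a subset of }\{C_w\}.
\end{equation}

We use Rouquier's definition of families \cite{R1}. Let $\cZ$ be the ring of integers of the totally real field generated by the numbers $\cos(2\pi/m_{st})$. Let $\cR$ be obtained from $\cZ[v^{\pm1}]$ by inverting $1+v\cZ[v]$. A \emph{family} is a minimal non-empty subset $\Lambda$ such that $e_\Lambda\in\sum_w\cR\,T_w$. These are Lusztig's families for Weyl groups with equal parameters \cite{R1}, and in type $B$ they are given by his symbols \cite{BK,Ch}.

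\subsection{Adams operations}

\begin{Def}
For $m\in\nZ$, let $\psi_m$ be the virtual character $w\mapsto\tr(w^m,V^*)$. For $E,F\in\Irr(W)$ we set
$$\mu_m(E,F)=\langle\chi_E\,\psi_m,\chi_F\rangle\in\nZ.$$
This depends only on $m$ modulo $e$, and $\mu_0(E,F)=0$ if $E\neq F$. The average over $m$ is
$$\mu(E,F)=\frac1e\sum_{m=0}^{e-1}\mu_m(E,F)=\frac1{|W|}\sum_{w\in W}\dim(V^w)\,\chi_E(w)\,\chi_F(w^{-1}).$$
\end{Def}

Our first main result is the following.

\begin{Th}\label{mainA}
For every finite complex reflection group $W$, every weight function and every $E\in\Irr(W)$, we have
$$\left(\frac{d_E\,s_E}{|W|}\right)^{d_E}=\prod_{F\in\Irr(W)}\ \prod_{m=1}^{e-1}\left(\frac{1-\zeta^m\,v^{2(N_E-N_F)/e}}{1-\zeta^m}\right)^{d_F\,\mu_m(E,F)}.$$
\end{Th}

Since $s_E(1)=|W|/d_E$, this determines $s_E$. Taking valuations gives the $\ba$-function.

\begin{Cor}\label{afun}
We have $\displaystyle \ba_E=\frac1{d_E}\sum_{F:\,N_F>N_E}d_F\,(N_F-N_E)\,\mu(E,F)$.
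\end{Cor}

\begin{Exa}
Let $W$ be of type $B_2$ with weights $a,b>0$, so that $e=4$. We have $N_V=0$, and the four linear characters have $N=\pm2a\pm2b$. Also $\psi_1=\psi_3=\chi_V$ and $\psi_2=1+\eps_1+\eps_2-\operatorname{sgn}$, where $\eps_1,\eps_2$ are the two remaining linear characters. For the trivial character the theorem gives
$$\frac{s_1}{8}=\left(\frac{1+v^{2a+2b}}2\right)^{2}\cdot\frac{1+v^{2a}}2\cdot\frac{1+v^{2b}}2\cdot\left(\frac{1+v^{2a+2b}}2\right)^{-1},$$
so $s_1$ is the Poincar\'e polynomial. For $E=V$ it gives $(s_V/4)^2=\prod\frac12(1+v^{\pm2a\pm2b})$, with the product over the four choices of signs. Thus $s_V=v^{2a}+v^{-2a}+v^{2b}+v^{-2b}$ and $\ba_V=\max(a,b)$.\finl
\end{Exa}

We now turn to the order. Let $\Delta_\theta(E)$ and $\sL_\theta(E)$ be the standard and simple modules of the rational Cherednik algebra with parameter $\theta L$, normalised as in \S\ref{sec-O}.

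\begin{Def}
We write $E\to F$ if $N_E<N_F$ and $\mu_m(E,F)\neq0$ for some $m$.
\end{Def}

\begin{Th}\label{mainB}
Let $W$ be a finite Coxeter group with positive integer weights. For $E,F\in\Irr(W)$, the following are equivalent.
\begin{enumerate}
\item $E\leq_{\LR}F$.
\item There is a sequence $E=E_0,\dots,E_k=F$ such that, for each $i$, either $E_{i-1}$ and $E_i$ are in the same family or $E_{i-1}\to E_i$.
\item There is a sequence $E=E_0,\dots,E_k=F$ such that, for each $i$, either $E_{i-1}$ and $E_i$ are in the same family or $[\Delta_\theta(E_{i-1}):\sL_\theta(E_i)]\neq0$ for some real $\theta>0$.
\end{enumerate}
\end{Th}

\begin{Exa}
Let $W$ be of type $B_n$, with weight $b\in\nZ_{>0}$ on the special generator and weight $1$ on the others. Let $\kappa(E)$ be the partition formed by the entries of the symbol of $E$, as in \cite{GuJ}. The families are the fibres of $\kappa$. Summing contents shows that $N_E$ is the sum of the squares of the parts of $\kappa(E)$, up to an additive constant.

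The value $\psi_m(w)$ is the sum of $d\cdot\operatorname{sign}(c)^{m/d}$ over the signed cycles $c$ of $w$ whose length $d$ divides $m$. By the Murnaghan--Nakayama rule, if $\mu_m(E,F)\neq0$ then the bipartition of $F$ is obtained from that of $E$ by removing a rim hook and adding one of the same length. This replaces two entries of the symbol by two others with the same sum. Hence $E\to F$ implies $\kappa(E)\lhd\kappa(F)$, and $\leq_{\LR}$ implies dominance by Theorem~\ref{mainB}. Dominance implies $\preceq_L$ by \cite{GuJ}, and $\preceq_L$ implies $\leq_{\LR}$ by \cite[Prop.~3.4]{Ge}. So in this case the order generated by the arrows and the families is the order on symbols.\finl
\end{Exa}

\section{On the standard modules of rational Cherednik algebras}

Throughout this section, $\theta_0$ is a complex number with $\re\theta_0\neq0$. Let $R=\nC[[t]]$, with fraction field $K$ and valuation $\nu$, and let $\theta=\theta_0+t$. We form $\cH_R=R\otimes\cH$ by means of $v\mapsto\exp(\pi\ii\theta)$. We number $\Irr(W)=\{E_1,\dots,E_h\}$ in any way such that $\re(\theta_0)N_{E_i}$ is non-decreasing in $i$.

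\subsection{Category $\cO$}\label{sec-O}

For a reflection $s$, let $\alpha_s\in V^*$ be an equation of its hyperplane. We normalise the rational Cherednik algebra over $R$ so that $y\in V$ acts on the standard module $\Delta(E)=R[V]\otimes E$ by
$$y(p\otimes u)=\partial_yp\otimes u-\theta\sum_s\lambda(s)\,\alpha_s(y)\,\frac{sp-p}{\alpha_s}\otimes su.$$
The Euler element acts in degree $k$ by $k+\theta N_E$, up to a constant independent of $E$ and $k$. The costandard module $\nabla(E)$ is the same graded $RW$-module, but $y$ acts on it by $\partial_y$. There is a unique homomorphism $\beta:\Delta(E)\to\nabla(E)$ that is the identity in degree $0$. Its matrix entries are polynomials in $\theta$, and it is the identity at $\theta=0$. So it is invertible over $K$, and we use it to regard $\Delta(E)$ as a submodule of $\nabla(E)$. Reduction modulo $t$ is indicated by the subscript $\theta_0$. The image of $\beta$ modulo $t$ is $\sL_{\theta_0}(E)$.

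We need the following results of \cite[\S\S2, 5]{GGOR} and \cite[\S\S4.1, 5]{R2}.
\begin{itemize}
\item[(O1)] Category $\cO$ over $R$ is the module category of a split quasi-hereditary $R$-algebra $A$, whose standard and costandard modules are the $\Delta(E)$ and $\nabla(E)$. If $F\neq E$ and $\sL_{\theta_0}(F)$ occurs in $\Delta_{\theta_0}(E)$, then $\theta_0(N_F-N_E)\in\nZ_{>0}$.

Explicitly, let $f_i$ be orthogonal primitive idempotents attached to the $\sL_{\theta_0}(E_i)$, and let $A_i=A(f_1+\dots+f_i)A$. Then $\Delta(E_i)=(A/A_{i-1})f_i$ and $\nabla(E_i)^*=f_i(A/A_{i-1})$. Multiplication identifies $\Delta(E_i)\otimes_R\nabla(E_i)^*$ with $A_i/A_{i-1}$. In the other order it is the pairing defined by $\beta$, up to a unit.

\item[(O2)] The algebra $A$ may be chosen to contain an idempotent $\eps$ such that $\eps A\eps=\cH_R$ and $M\mapsto\eps M$ is the Knizhnik--Zamolodchikov functor. A simple module is killed by $\eps$ exactly when it is torsion over $\nC[V]$. The module $\eps\Delta(E)$ is the monodromy representation of the connection $d+\theta\sum_s\lambda(s)\,s\,d\alpha_s/\alpha_s$ on $E$.
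\end{itemize}
This monodromy depends holomorphically on $\theta$ and is $E$ at $\theta=0$. Therefore $\eps\Delta(E)$ is free of rank $d_E$ and has character $\chi_E$.

Since $\beta$ is invertible over $K$, we have $K\otimes A=\bigoplus_E\End_K(K\otimes\Delta(E))$. Let $A_\Lambda$ be the set of elements of $A$ whose components outside $\Lambda$ vanish. Then $\eps A_\Lambda\eps=R\otimes\cH_\Lambda$. Since $A/A_i$ is free over $R$, we have $A_i=A_{\{E_1,\dots,E_i\}}$. By (O1), the projection onto the $E_i$-component identifies
\begin{equation}\label{layer}
A_i/A_{i-1}=\Hom_R\bigl(\nabla(E_i),\Delta(E_i)\bigr).
\end{equation}

\subsection{A sum formula}\label{sec-sum}

The module $\coker\beta=\nabla(E)/\Delta(E)$ has finite length, so it has a class in the Grothendieck group of category $\cO$ at $\theta_0$.

\begin{Prop}\label{sum}
We have
$$[\coker\beta]=\sum_F\mu_{\theta_0(N_F-N_E)}(E,F)\,[\Delta_{\theta_0}(F)],$$
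where $F$ runs over the representations such that $\theta_0(N_F-N_E)\in\nZ_{>0}$.
\end{Prop}

\begin{proof}
Consider the space $R[V]\otimes\bigwedge V^*\otimes E$ of polynomial differential forms with values in $E$. Choose dual bases $(x_k)$ of $V^*$ and $(y_k)$ of $V$. Let $\sd=\sum_k dx_k\wedge y_k$, let $\sd_0$ be the de Rham differential, and let $\iota$ be contraction with the Euler vector field. These operators commute with $W$, and $\beta\,\sd=\sd_0\,\beta$.

Since $d\alpha_s\wedge s\xi=d\alpha_s\wedge\xi$ for $\xi\in\bigwedge V^*$, we have
$$\sd=\sd_0-\theta\sum_s\lambda(s)\,\sd_s\otimes s,\qquad\text{where }\ \sd_s\eta=\frac{d\alpha_s}{\alpha_s}\wedge(s\eta-\eta).$$
As $\iota(d\alpha_s/\alpha_s)=1$ and $\iota$ commutes with $s$, we get $\iota\,\sd_s+\sd_s\iota=s-1$.

Fix $m\geq1$ and $F\in\Irr(W)$, and set
$$X^j=\Hom_W\Bigl(F,\ K[V]_{m-j}\otimes{\textstyle\bigwedge^j}V^*\otimes E\Bigr).$$
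On $X^j$ we have $\iota\,\sd_0+\sd_0\iota=m$ and $\iota\,\sd+\sd\,\iota=\gamma$, where $\gamma=m-\theta(N_F-N_E)\neq0$. In particular $(X,\iota)$ is exact.

Let $b_j$ be a basis of the kernel of $\iota$ in $X^j$, and let $\rho_j$ be its cardinality. We have $\iota\,\sd_0b_{j-1}=m\,b_{j-1}$ and $\iota\,\sd\,b_{j-1}=\gamma\,b_{j-1}$. So $(b_j,\sd_0b_{j-1})$ and $(b_j,\sd\,b_{j-1})$ are bases of $X^j$, and the second has determinant $(\gamma/m)^{\rho_{j-1}}$ with respect to the first.

Define square matrices $B_j$ by $\beta b_j\equiv B_jb_j$ modulo the span of $\sd_0b_{j-1}$. Then $\beta\,\sd\,b_{j-1}=\sd_0\beta b_{j-1}=B_{j-1}\sd_0b_{j-1}$. Hence
$$\det(\beta|X^j)\,(\gamma/m)^{\rho_{j-1}}=\det B_j\,\det B_{j-1}.$$
In the alternating product over $j$ the right-hand sides cancel, and we obtain
$$\prod_j\det(\beta|X^j)^{(-1)^j}=(\gamma/m)^{\rho},\qquad \rho=\sum_j(-1)^j\rho_j=\sum_j(-1)^{j+1}j\dim X^j.$$
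Newton's identity says that $\sum_j(-1)^{j+1}j\,S^{m-j}V^*\otimes\bigwedge^jV^*$ has character $\psi_m$. So $\rho=\mu_m(E,F)$. Also $\nu(\gamma)$ equals $1$ if $m=\theta_0(N_F-N_E)$, and $0$ otherwise.

Let $c(q)$ be the graded $W$-character of $\coker\beta$, where multiplicities are counted by length over $R$. Taking valuations above, for all $m$ and $F$, gives
$$c(q)\cdot\sum_j(-q)^j\,{\textstyle\bigwedge^j}V^*=\sum_{F:\ m=\theta_0(N_F-N_E)\in\nZ_{>0}}\mu_m(E,F)\,q^m\,F.$$
Multiply by $\sum_kq^kS^kV^*$, which is the inverse of the second factor on the left. This shows that the two sides of the proposition have the same character with respect to $W$ and the Euler element. Such characters determine classes in the Grothendieck group.
\end{proof}

Applying $\eps$, we find that the length of $\eps\nabla(E)/\eps\Delta(E)$ over $R$ is
\begin{equation}\label{J}
J_E(\theta_0)=\sum_{F:\ m=\theta_0(N_F-N_E)\in\nZ_{>0}}d_F\,\mu_m(E,F).
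\end{equation}

\begin{Def}
A subset $\Lambda\subset\Irr(W)$ is \emph{$\theta_0$-closed} if $[\Delta_{\theta_0}(E):\sL_{\theta_0}(F)]=0$ for all $E\notin\Lambda$ and $F\in\Lambda$.
\end{Def}

\begin{Lem}\label{closed}
The set $\Lambda$ is $\theta_0$-closed if and only if $\mu_m(E,F)=0$ whenever $E\notin\Lambda$, $F\in\Lambda$ and $m=\theta_0(N_F-N_E)\in\nZ_{>0}$.
\end{Lem}

\begin{proof}
The modules $\Delta_{\theta_0}(E)$ and $\nabla_{\theta_0}(E)$ have the same character, hence the same composition factors.

Assume that $\Lambda$ is $\theta_0$-closed. By unitriangularity, the standard modules and the simple modules labelled outside $\Lambda$ span the same subgroup of the Grothendieck group. If $E\notin\Lambda$, then $[\coker\beta]$ lies in this subgroup. The required vanishing follows from Proposition~\ref{sum}.

Conversely, assume the vanishing and let $E\notin\Lambda$. Let $F\neq E$ label a composition factor of $\Delta_{\theta_0}(E)$. Then $\sL_{\theta_0}(F)$ occurs in $\nabla_{\theta_0}(E)/\sL_{\theta_0}(E)$, which is a quotient of $\coker\beta$. By Proposition~\ref{sum}, it occurs in some $\Delta_{\theta_0}(E')$ with $E'\notin\Lambda$ and $E'$ later than $E$ in our numbering. By descending induction, $F\notin\Lambda$.
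\end{proof}

\subsection{Discriminants of ideals}

The form $(x,y)\mapsto\tau(xy)$ is unimodular on $\cH_R$, and the simple components of $K\otimes\cH$ are orthogonal for it. If $M$ is a full lattice in a sum of simple components, let $\delta(M)$ be the valuation of its Gram determinant.

Let $M_i$ be the projection of $\eps A_i\eps$ onto the $E_i$-component. For $E=E_i$, formula \eqref{layer} gives $M_i=\Hom_R(\eps\nabla(E),\eps\Delta(E))$. This is a sublattice of colength $d_EJ_E(\theta_0)$ in $\End_R(\eps\Delta(E))$. The latter is unimodular for $\tr(xy)$, and $\tau=s_E^{-1}\tr$ on this component. Hence
\begin{equation}\label{disc}
\delta(M_i)=2d_E\,J_E(\theta_0)-d_E^2\,\nu(s_E).
\end{equation}

\begin{Prop}\label{crit}
Assume that $W$ is a Coxeter group. For every $\Lambda\subset\Irr(W)$ we have
$$\delta(R\otimes\cH_\Lambda)\ \geq\ \sum_{E_i\in\Lambda}\delta(M_i),$$
with equality if and only if $\Lambda$ is $\theta_0$-closed.
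\end{Prop}

\begin{proof}
For $E_i\in\Lambda$, let $Q_i=A_i/\bigl(A_{i-1}+(A_i\cap A_\Lambda)\bigr)$. This is an $A$-bimodule of finite length. Filter $R\otimes\cH_\Lambda$ by its intersections with the $\eps A_i\eps$. The projection of the $i$-th step onto the $E_i$-component is a sublattice $M_i'\subset M_i$, and $M_i/M_i'=\eps Q_i\eps$. Take a basis adapted to the filtration. Replacing each basis vector by its last component is a unitriangular change of basis over $K$, so
$$\delta(R\otimes\cH_\Lambda)=\sum_{E_i\in\Lambda}\delta(M'_i)=\sum_{E_i\in\Lambda}\bigl(\delta(M_i)+2\operatorname{length}_R(\eps Q_i\eps)\bigr).$$
This proves the inequality. The equality case follows from two claims.

\medskip
\emph{Claim 1: $\Lambda$ is $\theta_0$-closed if and only if all $Q_i$ vanish.}

The rank of $f_i\Delta(E)$ is $[\Delta_{\theta_0}(E):\sL_{\theta_0}(E_i)]$. So $\Lambda$ is $\theta_0$-closed exactly when $f_i\in A_\Lambda$ for all $E_i\in\Lambda$. If $f_i\in A_\Lambda$, then $Q_i=0$ because $A_i=A_{i-1}+Af_iA$. If $Q_i=0$, we can write $f_i=a+a'$ with $a\in f_iA_{i-1}f_i$ and $a'\in f_iA_\Lambda f_i$. The ring $f_iAf_i$ is local, and $a$ is not a unit in it since $f_i\notin A_{i-1}$. So $a'$ is a unit and $f_i\in A_\Lambda$.

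\medskip
\emph{Claim 2: if all $\eps Q_i\eps$ vanish, then all $Q_i$ vanish.}

Otherwise, let $i$ be minimal with $Q_i\neq0$. Let $Y\subset Y'$ be the images of $A_{i-1}\subset A_i$ in the torsion-free $R$-module $A/A_\Lambda$. Then $Y'/Y=Q_i$ and $Y'\subset K\otimes Y$. By minimality of $i$, the bimodule $Y$ is filtered by the bimodules $\Delta(E_j)\otimes\nabla(E_j)^*$ with $j<i$ and $E_j\notin\Lambda$.

A simple sub-bimodule $X$ of $Q_i$ is killed by $t$, so it embeds in $t^{-1}Y/Y\cong Y/tY$. It therefore embeds in some $\Delta_{\theta_0}(F)\otimes\nabla_{\theta_0}(F)^*$. Thus $X\cong S\otimes S'^*$, where $S$ is a simple submodule of $\Delta_{\theta_0}(F)$ and $S'$ is a simple quotient of $\nabla_{\theta_0}(F)$.

As $W$ is real, category $\cO$ has a duality which fixes the simple modules and exchanges $\Delta_{\theta_0}(F)$ and $\nabla_{\theta_0}(F)$ \cite[\S4.2]{GGOR}. So $S'$ also embeds in $\Delta_{\theta_0}(F)$. This module is free over $\nC[V]$, so $\eps S$ and $\eps S'$ are non-zero by (O2). Hence $\eps X\eps\neq0$, a contradiction.
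\end{proof}

\section{Proof of the main results}

The strip $\Omega=\{\theta_0\in\nC\mid 0<\re\theta_0\leq2\}$ is in bijection with $\nC^\times$ through $v=\exp(\pi\ii\theta_0)$. We shall count zeros over $\Omega$, and the following identity will evaluate the totals.

\begin{Lem}\label{total}
We have $\sum_Fd_F\,(N_E-N_F)\,\mu(E,F)=d_EN_E$.
\end{Lem}

\begin{proof}
The class function $\sum_F\mu(E,F)\chi_F$ is $w\mapsto\dim(V^w)\chi_E(w)$. Evaluating it at $1$ gives $\sum_Fd_F\,\mu(E,F)=n\,d_E$. The element $z$ is a combination of reflections, so evaluating it at $z$ gives $\sum_Fd_FN_F\,\mu(E,F)=(n-1)d_EN_E$.
\end{proof}

\subsection{The product formula}

Let $\theta_0\in\Omega$. We apply Section~3 both to $\theta_0$ and to $\theta_0-4$. These two parameters give the same algebra $\cH_R$, with the same labelling of characters. Their real parts have opposite signs, so we may use opposite numberings of $\Irr(W)$.

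Let $I_i=R\otimes\cH_{\{E_1,\dots,E_i\}}$, in the numbering for $\theta_0$. Its orthogonal complement is $I_i^\perp=R\otimes\cH_{\{E_{i+1},\dots,E_h\}}$. Thus the $I_i^\perp$ form the filtration attached to $\theta_0-4$. The form $\tau$ is unimodular and the $I_i$ are direct summands of $\cH_R$, so $\tau$ pairs $I_i/I_{i-1}$ perfectly with $I_{i-1}^\perp/I_i^\perp$. The two lattices obtained in the $E_i$-component are therefore dual to each other, and their values of $\delta$ add up to zero. By \eqref{disc}, for every $E$,
\begin{equation}\label{schur}
d_E\,\nu(s_E)=J_E(\theta_0)+J_E(\theta_0-4).
\end{equation}

Set $j_F(\theta_0)=d_F\,\mu_m(E,F)$ if $m=\theta_0(N_F-N_E)$ is a non-zero integer, and $j_F(\theta_0)=0$ otherwise. Since $N_F-N_E\in e\nZ$, replacing $\theta_0$ by $\theta_0-4$ does not change $m$ modulo $e$. So \eqref{J} reads
\begin{equation}\label{split}
J_E(\theta_0)=\sum_{F:\,N_F>N_E}j_F(\theta_0),\qquad J_E(\theta_0-4)=\sum_{F:\,N_F<N_E}j_F(\theta_0).
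\end{equation}
Hence the left-hand side of Theorem~\ref{mainA} has order $\sum_Fj_F(\theta_0)$ at $\theta_0$.

Now consider the right-hand side, which is a rational function of $v$. Its factors with $N_F=N_E$ are equal to $1$. If $N_F\neq N_E$, the function
$$1-\zeta^mv^{2(N_E-N_F)/e}=1-\exp\Bigl(\tfrac{2\pi\ii}{e}\bigl(m-\theta(N_F-N_E)\bigr)\Bigr)$$
has simple zeros exactly where $\theta(N_F-N_E)\equiv m$ modulo $e$. As $\mu_0(E,F)=0$, the right-hand side also has order $\sum_Fj_F(\theta_0)$ at $\theta_0$.

The two sides thus have the same zeros and poles in $\nC^\times$, and both equal $1$ at $v=1$. So they differ by a power of $v$. The quantity $\val+\deg$ equals $2d_EN_E$ on the left, by (H3). On the right it equals $2\sum_Fd_F(N_E-N_F)\mu(E,F)$. These agree by Lemma~\ref{total}, which proves Theorem~\ref{mainA}.\qed

\subsection{Ideals and the Kazhdan--Lusztig basis}

From now on we are in the setting of \S\ref{sec-KL}, and we regard $\cH$ and the $\cH_\Lambda$ as defined over $\nR[v^{\pm1}]$. Let $\flat$ be the anti-automorphism $T_w\mapsto T_{w^{-1}}$. The basis $(T_w)$ is orthonormal for the form $(x,y)=\tau(xy^\flat)$. Both $\flat$ and the bar involution fix every $e_\Lambda$, as one sees by specialising characters at $v=1$.

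\begin{Prop}\label{real}
For $\Lambda\subset\Irr(W)$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\cH_\Lambda$ is spanned by linear combinations of the $C_w$ with coefficients in $\nR$.
\item[(b)] $\Lambda$ is $\theta_0$-closed for all real $\theta_0>0$.
\item[(c)] If $E\to F$ and $F\in\Lambda$, then $E\in\Lambda$.
\end{enumerate}
\end{Prop}

\begin{proof}
The three conditions are unchanged when $L$ is multiplied by a positive integer, so our divisibility assumption is harmless. If $N_F\neq N_E$ and $\theta_0$ runs over $\Omega$, the integer values of $\theta_0(N_F-N_E)$ are $2|N_F-N_E|$ consecutive integers. They cover each class modulo $e$ equally often. By Lemma~\ref{closed}, both (b) and (c) are therefore equivalent to $\Lambda$ being $\theta_0$-closed for all $\theta_0\in\Omega$. We show that (a) is also equivalent to this.

\medskip
\emph{Step 1: an integer which detects (a).}
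Let $\omega$ be the exterior product of a basis of $\cH_\Lambda$. The bases $(T_w)$ and $(C_w)$ induce two bases of the exterior power, giving $T$-coordinates and $C$-coordinates for $\omega$. Normalise $\omega$ so that its $T$-coordinates are polynomials in $v$, not all vanishing at $0$. The same then holds for its $C$-coordinates, since the transition matrix is invertible over $\nZ[v]$.

Let $k\geq0$ be the largest degree of a $C$-coordinate. Since $\cH_\Lambda$ is a direct summand of $\cH$, condition (a) holds if and only if $k=0$. Since $\cH_\Lambda$ is bar-stable and the $C_w$ are bar-invariant, $\overline\omega=c\,v^{-k}\omega$ for some $c\in\nR^\times$.

\medskip
\emph{Step 2: $k$ in terms of a Gram determinant.}
Let $k'$ be the largest degree of a $T$-coordinate of $\omega$. We have $\overline{T_w}\,T_{w_0}=T_{ww_0}$ for all $w$. Hence, if we apply right multiplication by $T_{w_0}$ to $\overline\omega$, the smallest valuation of a $T$-coordinate of the result is $-k'$. On the other hand, this multiplication has determinant $\pm v^{\sum_{E\in\Lambda}d_E^2N_E}$ on $\cH_\Lambda$. Comparing with Step~1 gives
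$$k=k'+\sum_{E\in\Lambda}d_E^2N_E.$$

Let $D$ be the Gram determinant of $(\ ,\ )$ on our basis of $\cH_\Lambda$. It is the sum of the squares of the $T$-coordinates of $\omega$. These are real polynomials, so $D(0)\neq0$ and $\deg D=2k'$. Thus $D$ has exactly $2k'$ zeros in $\nC^\times$. As $\flat$ is an involution of $\cH_\Lambda$, the polynomial $D$ is also, up to sign, the Gram determinant of $\tau(xy)$. Therefore
\begin{equation}\label{k}
2k=\sum_{\theta_0\in\Omega}\delta(R\otimes\cH_\Lambda)+2\sum_{E\in\Lambda}d_E^2N_E.
\end{equation}

\emph{Step 3: summing the local bounds.}
For $E=E_i$, formulas \eqref{disc} and \eqref{schur} give $\delta(M_i)=d_E\bigl(J_E(\theta_0)-J_E(\theta_0-4)\bigr)$. By the first paragraph of the proof, $\sum_{\theta_0\in\Omega}j_F(\theta_0)=2|N_F-N_E|\,d_F\,\mu(E,F)$. Using \eqref{split} and Lemma~\ref{total}, we get
$$\sum_{\theta_0\in\Omega}\delta(M_i)=2d_E\sum_Fd_F\,(N_F-N_E)\,\mu(E,F)=-2d_E^2N_E.$$
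So \eqref{k} becomes
$$2k=\sum_{\theta_0\in\Omega}\Bigl(\delta(R\otimes\cH_\Lambda)-\sum_{E_i\in\Lambda}\delta(M_i)\Bigr).$$
By Proposition~\ref{crit}, each term is non-negative, and it vanishes exactly when $\Lambda$ is $\theta_0$-closed.
\end{proof}

\subsection{The order on families}

\begin{Lem}\label{integral}
The ideal $\cH_\Lambda$ is spanned by a subset of $\{C_w\}$ if and only if $\Lambda$ is a union of families and satisfies condition (a) of Proposition~\ref{real}.
\end{Lem}

\begin{proof}
Assume that $\cH_\Lambda$ has basis $(C_x)_{x\in X}$. Condition (a) is clear. The Gram matrix of this basis for $(\ ,\ )$ is congruent to the identity modulo $v\nZ[v]$, so it is invertible over $\cR$. As $e_\Lambda$ is the orthogonal projection of $1$ onto the span of $\cH_\Lambda$, its coefficients lie in $\cR$. Hence $\Lambda$ is a union of families.

Conversely, assume that $\Lambda$ is a union of families. Let $P=(p_{wy})$ be the matrix of multiplication by $e_\Lambda$ in the basis $(T_w)$. It is symmetric and idempotent, with entries in $\cR\subset\cZ((v))$. In particular
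$$p_{ww}=\sum_yp_{wy}^2.$$
The coefficients are real, so this forces all entries to lie in $\cZ[[v]]$. At $v=0$, the same relation shows that every Galois conjugate of the algebraic integer $p_{ww}(0)$ lies in $[0,1]$. Hence $p_{ww}(0)$ is $0$ or $1$, and $p_{wy}(0)=0$ for $y\neq w$. So $P(0)$ is the projection onto the span of $(T_x)_{x\in X}$, for some $X\subset W$.

Now assume also that $\cH_\Lambda$ is spanned by a subspace $U\subset\bigoplus_w\nR C_w$. The image under $P$ of the lattice $\bigoplus_w\nR[[v]]T_w=\bigoplus_w\nR[[v]]C_w$ is then $\nR[[v]]\otimes U$. Reducing modulo $v$ and using $C_w\equiv T_w$, we find that $U$ is the span of $(C_x)_{x\in X}$.
\end{proof}

We can now prove Theorem~\ref{mainB}. Each of its three conditions defines a preorder on $\Irr(W)$, and a preorder is determined by its lower sets. By \eqref{lower} and Lemma~\ref{integral}, the lower sets of the first are the unions of families that satisfy (a). Those of the second are the unions of families that satisfy (c). Those of the third are the unions of families that satisfy (b). These three collections coincide by Proposition~\ref{real}.\qed

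\begin{Rem}
The function $N$ is constant on families. Indeed, the spectral projections of $T_{w_0}^2$ have coefficients in $\cR$, because a difference of two distinct powers of $v$ is a unit there. As $N$ increases strictly along arrows, the equivalence classes of $\leq_{\LR}$ are exactly the families.
\end{Rem}

\begin{Rem}
The partition into families is an input in Theorem~\ref{mainB}. We have not shown that it is itself generated by the pairs with $N_E=N_F$ and $\mu_m(E,F)\neq0$ for some $m$. On the other hand, Lemma~\ref{closed} holds for all complex reflection groups. So the arrows generate the order given by decomposition numbers in that generality too.
\end{Rem}

\end{document}
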